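\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\Pro}{\mathcal{P}}
\newcommand{\Fl}{\mathcal{F}l}
\newcommand{\Gr}{\mathcal{G}r}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\h}{\mathfrak{t}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
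\newcommand{\ord}{\operatorname{ord}}
\newcommand{\gr}{\operatorname{gr}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}
\title[Affine Springer fibers and Procesi sheaves]{Affine Springer fibers and Procesi sheaves: a global and integral isomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Boixeda Alvarez and Losev identified a completion of the complex equivariant Borel--Moore homology of an equivalued unramified affine Springer fiber with a completion of a bimodule built from a Procesi bundle. We prove such an isomorphism without completion, for every reductive group, and with integer coefficients. It also holds in equivariant K-theory and, using exotic affine Springer fibers in characteristics $2$ and $3$, for unequal twists along long and short roots. Over $\C$, we show that the negative twists compute compactly supported cohomology. As an application, the equivariant K-theory of these fibers is invariant under Langlands duality.
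\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $G$ be a connected reductive group over an algebraically closed field $\Bbbk$, with maximal torus $T$ and Weyl group $W$. We write $\Lambda,\Lambda^*$ for the cocharacter and character lattices and $\Phi\supset\Phi^+$ for the roots and the positive roots. Set $\widetilde W:=\Lambda\rtimes W$, $\h:=\Lambda\otimes\C$ and $T^\vee:=\Spec\C[\Lambda]$.

For $\Bbbk=\C$, Boixeda Alvarez and Losev compared two bimodules. One is
$$B_d=\Hom(\Pro_{rat},\Pro_{rat}\otimes\Ocal(d)),$$
where $\Pro_{rat}$ is a Procesi bundle on the smooth locus of a partial resolution of $(\h\oplus\h^*)/W$. The other is the complex equivariant Borel--Moore homology of the affine Springer fiber of $t^d\gamma$ in the affine flag variety, where $\gamma\in\h$ is regular. By \cite[Theorem 1.1]{BL}, they become isomorphic when the first is completed at $0\in\h^*$ and the second at $1\in T^\vee$. In this paper we remove the completion. We also allow integer coefficients, K-theory, and more general twists.

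We begin with the coherent side. Two cases are treated in parallel:
\begin{itemize}
\item[(H)] $R:=\operatorname{Sym}_\Z(\Lambda^*)$, and $y_\chi:=\chi$ for $\chi\in\Lambda^*$;
\item[(K)] $R:=\Z[\Lambda^*]$, and $y_\chi:=1-e^{-\chi}$.
\end{itemize}
Let $A:=R[\Lambda]$, with $R$-basis $z^\lambda$, and let $H:=A\#W$. We write $F\subset\K$ for the fraction fields of $R\subset A$. For a root $\alpha$, put
$$x_\alpha:=1-z^{\alpha^\vee},\qquad I_\alpha:=(x_\alpha,y_\alpha)\subset A.$$
Fix a $W$-invariant function $\theta:\Phi\to\Z_{\geqslant0}$. The setting of \cite{BL} is $\theta=1$. For $d\geqslant 0$, put $d_\alpha:=d\theta_\alpha$, $\Delta:=\prod_{\alpha\in\Phi^+}y_\alpha^{\theta_\alpha}$, and
\begin{equation}\label{eq:J}
J_d:=\bigcap_{\p}\Big(\prod_{\alpha\in\Phi^+}I_\alpha^{d_\alpha}\Big)R_\p[\Lambda]\subset A,\qquad L_d:=\Delta^{-d}J_d,
\end{equation}
where $\p$ runs over the height one primes of $R$. The simpler formula $J_d=\bigcap_\alpha I_\alpha^{d_\alpha}$ holds in case (K). In case (H) it holds after inverting $2$, and also over $\Z$ if at most one positive root lies in $2\Lambda^*$, see Remark \ref{Rem:J}.

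The group $W$ acts on the graded ring $\bL:=\bigoplus_{d\geqslant0}L_d$. Consider
$$\widetilde X:=\Proj\bL\longrightarrow X:=\Proj\bL^W\longrightarrow Y:=\Spec A^W.$$
Let $\Pro(d)$ be the direct image of $\Ocal_{\widetilde X}(d)$ on $X$, and let $\Pro:=\Pro(0)$. The algebra $H$ acts on these sheaves. So $\Hom_X(\Pro,\Pro(d))$ is an $H$-bimodule. Passing to the generic point embeds it into $\End_{\K^W}(\K)=\K\#W$.

Now we turn to the constructible side. A \emph{regular datum of type $\theta$} consists of a finite dimensional $G$-module $N=\bigoplus_{i\geqslant0}N^i$ and a vector $\gamma=\sum_i\gamma^i\in N^T$, such that:
\begin{itemize}
\item the nonzero weights of $N$ are the roots, each with multiplicity one, and $\alpha$ occurs in the submodule $N^{\theta_\alpha}$;
\item $\g_\alpha\gamma\neq0$ for every root $\alpha$.
\end{itemize}
The \emph{standard datum} is $\Bbbk=\C$, $N=N^1=\g$, with $\gamma\in\h$ regular. In types $B,C,F_4$ in characteristic $2$, and in type $G_2$ in characteristic $3$, there are ``exotic'' data of every type $\theta$, see Lemma \ref{Lem:data}.

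Let $\mathbf I$ be the standard Iwahori subgroup and $\Fl=G((t))/\mathbf I$. Let $\bN\subset N[[t]]$ be the preimage of the sum of the weight spaces of $N$ with weights in $\Phi^+\cup\{0\}$. Set
$$e_d:=\sum_it^{di}\gamma^i,\qquad \Fl_{e_d}:=\{g\mathbf I\mid g^{-1}e_d\in\bN\}.$$
For the standard datum this is the fiber studied in \cite{BL}.

We write $h^T$ for the equivariant Chow group in case (H), and for the Grothendieck group of equivariant coherent sheaves in case (K). Our fibers are paved by affine spaces, so for $\Bbbk=\C$ the former is $H^{BM}_T(\Fl_{e_d},\Z)$. Represent $z^\lambda\in\widetilde W$ by $t^{-\lambda}\in T((t))$. Localization to the fixed points is then a map
$$\iota:h^T(\Fl_{e_d})\longrightarrow\bigoplus_{w\in\widetilde W}Fw=F[\Lambda]\#W\subset\K\#W.$$

\begin{Thm}\label{Thm:iso}
For every $G$, every regular datum and every $d\geqslant0$, in both cases \textup{(H)} and \textup{(K)}, the map $\iota$ is an isomorphism
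$$h^T(\Fl_{e_d})\xrightarrow{\ \sim\ }\Hom_X(\Pro,\Pro(d))=\Hom_{A^W}(A,L_d).$$
\end{Thm}

Under $\iota$, the left action of $A$ comes from the equivariant parameters and the lattice translations. For the standard datum in case (H), the two $H$-actions are those of \cite{BL}. Tensoring with $\C$ and completing, we recover \cite[Theorem 1.1]{BL}. For simple $G$, the exotic data extend that theorem to every line bundle on the smooth locus of a $\Q$-factorial terminalization that has nonnegative degree on the general fibers of the exceptional divisors. Both claims are proved in Section \ref{SS_completion}.

The next result shows that $\Pro$ has the defining properties of a Procesi sheaf over $\Z$, and lets us change coefficients. It is the counterpart of \cite[Proposition 3.1]{BL}. Put $\Ecal(d):=\sHom(\Pro,\Pro(d))$.

\begin{Thm}\label{Thm:vanishing}
The scheme $X$ is normal, and is projective and birational over $Y$. For $d\geqslant0$, the sheaves $\Pro(d)$ and $\Ecal(d)$ are maximal Cohen--Macaulay and have no higher cohomology. For every commutative ring $C$, we have
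$$h^T(\Fl_{e_d})\otimes_\Z C\cong R\Gamma(X_C,\Ecal(d)_C).$$
\end{Thm}

There is no Springer fiber for $d<0$. Nevertheless, the negative twists also have a topological meaning.

\begin{Thm}\label{Thm:negative}
Take the standard datum and case \textup{(H)}. For $d\geqslant0$, there is an isomorphism of $A_\C$-modules
$$H^*_{T,c}(\Fl_{e_d},\C)\cong\bigoplus_{i\geqslant0}H^i\big(X_\C,\sHom(\Pro(d),\Pro)_\C\big).$$
The left side is equivariant cohomology with compact support. On the right side, $A_\C$ acts through $\Pro(d)$.
\end{Thm}

Let us compare these theorems with earlier work, which uses coefficients of characteristic $0$. For the fiber in the affine Grassmannian, the identification of the homology with $L_d\otimes\C$ is due to Kivinen \cite{Ki1}, building on \cite{GKM2}. In case (H) with $\theta=1$, the variety $X_\C$ is the one studied by Gorsky, Kivinen and Oblomkov \cite{GKO}, who attach sheaves on it to Grassmannian fibers. Its K-theoretic version is mentioned in \cite{Ki2}. The definitions of $X$ and $\Pro$ follow Haiman's for $\operatorname{GL}_n$ \cite{Ha}.

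In the affine flag variety, uncompleted statements are available for $\operatorname{GL}_n$. One is indicated in the introduction of \cite{BL}, and Carlsson and Mellit \cite{CM} describe the homology inside the affine nil Hecke algebra. Characters at other slopes, again for $\operatorname{GL}_n$, are computed in \cite{BHM}. We know of no earlier version of Theorem \ref{Thm:iso} for general $G$, over $\Z$, in K-theory, or for nonconstant $\theta$. We do not treat loop rotation, so we do not extend the deformed statement \cite[Theorem 6.1]{BL}.

Here is an application for which both K-theory and the absence of completion are needed. In case (K), the ring $A=\Z[\Lambda^*\oplus\Lambda]$ is the same for $G$ and for its Langlands dual group $G^\vee$.

\begin{Cor}\label{Cor:duality}
Let $\Fl_{e_d}$ and $\Fl_{e_d}^\vee$ be the fibers attached to standard data for $G$ and $G^\vee$. There is an isomorphism of $A$-$H$-bimodules
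$$K^T(\Fl_{e_d})\cong K^{T^\vee}(\Fl_{e_d}^\vee).$$
It exchanges equivariant parameters with lattice translations.
\end{Cor}

A related symmetry, on the homology of the positive part of the fiber for $\operatorname{GL}_n$, was found in \cite{CM}.

The proofs rest on two ideas, and neither involves Cherednik algebras. The first is that both sides of Theorem \ref{Thm:iso} are determined at the height one primes of $R$, where one can compute. Such reductions to rank one are familiar from \cite{GKM2,BFM,BFN}. Over $\Z$, the prime $2$ can involve several roots at once. The second idea is to degenerate $\bigoplus_dh^T(\Fl_{e_d})$ to a direct sum of free modules over polynomial rings, indexed by the cones of a fan. This refines the Schubert filtration of \cite[Section 6]{BFN}. The relevance of such fans to the Cohen--Macaulay property of Coulomb branches was pointed out in \cite{HS}. We move lattice points off the walls by a generic shift, as in \cite{BS}.

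The paper is organized as follows. Section \ref{S_coherent} computes $\Hom_{A^W}(A,L_d)$, and Section \ref{S_homology} computes $h^T(\Fl_{e_d})$. Section \ref{S_degeneration} constructs the degeneration. The three theorems are proved in Section \ref{S_proofs}. Section \ref{S_applications} contains the comparison with \cite{BL} and the proof of Corollary \ref{Cor:duality}.

\section{The coherent bimodule}\label{S_coherent}
In this section we describe $\Hom_{A^W}(A,L_d)$ one prime at a time. For a height one prime $\p\subset R$, put
$$A_\p:=R_\p[\Lambda],\qquad \Psi:=\{\alpha\in\Phi^+\mid y_\alpha\in\p\},\qquad W_\Psi:=\langle s_\alpha\mid\alpha\in\Psi\rangle.$$

\subsection{Primes of height one}
\begin{Lem}\label{Lem:Psi}
Each $y_\alpha$ with $\alpha\in\Psi$ is a uniformizer of $R_\p$. If $|\Psi|\geqslant2$, then we are in case \textup{(H)}, $\p=(2)$, and $\Psi=\Phi^+\cap2\Lambda^*$. Distinct $\alpha,\beta\in\Psi$ are orthogonal, and $i\alpha+j\beta$ is not a root for nonzero integers $i,j$.
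\end{Lem}
\begin{proof}
Since $\langle\alpha,\alpha^\vee\rangle=2$, a root equals $\chi$ or $2\chi$ with $\chi$ primitive. So the prime factorization of $y_\alpha$ is one of
$$\chi,\qquad 2\cdot\chi,\qquad 1-e^{-\chi},\qquad(1-e^{-\chi})(1+e^{-\chi}).$$
Every factor other than $2$ determines $\pm\chi$. This gives the first two claims.

If $\alpha,\beta\in2\Lambda^*$ are nonproportional roots, both of their Cartan integers are even. Their product is at most $3$, so both vanish. Applying this to $\alpha$ and $i\alpha+j\beta$ gives the last claim.
\end{proof}

Let $U\subset\Psi$ and let $U^\vee$ be the corresponding set of coroots. A \emph{prime of type $U$} is a minimal prime $\q\subset A_\p$ over the ideal generated by $\p$ and the $x_\alpha$, $\alpha\in U$. The quotient by this ideal is $\kappa[\Lambda/\Z U^\vee]$, where $\kappa$ is the residue field of $\p$.

This quotient is reduced. Indeed, if $U\neq\varnothing$ and $\operatorname{char}\kappa\neq0$, then $U\subset2\Lambda^*$, and the characters $\alpha/2$ split off $\Z U^\vee$ as a direct summand of $\Lambda$. Hence a uniformizer of $R_\p$ and the $x_\alpha$, $\alpha\in U$, form a regular system of parameters in the local ring $A_\q$. Let $\ord_\q$ be the $\q$-adic valuation of $\K$. Since $\q$ defines a coset of a subtorus,
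\begin{equation}\label{eq:coset}
z^\lambda-1\in\q\quad\Longrightarrow\quad\lambda\in\Q U^\vee.
\end{equation}

For $m\in\Z^\Psi$, write $m(U):=\sum_{\alpha\in U}m_\alpha$ and $I^m:=\prod_{\alpha\in\Psi}I_\alpha^{\max(m_\alpha,0)}A_\p$.

\begin{Lem}\label{Lem:valuations}
\begin{enumerate}
\item An element $f\in F[\Lambda]$ lies in $I^m$ if and only if $\ord_\q f\geqslant m(U)$ for every $U\subset\Psi$ and every $\q$ of type $U$.
\item Let $\q$ have type $U$. If $w\in W$ satisfies $w(a)-a\in\q$ for all $a\in A$, then $w\in W_\Psi$.
\end{enumerate}
\end{Lem}
\begin{proof}
The inequalities in (1) are clearly necessary. For $U=\varnothing$ they say that $f\in A_\p$. If $\Psi=\{\alpha\}$, they suffice because the powers of the complete intersection ideal $I_\alpha A_\p$ have no embedded primes.

Suppose $|\Psi|\geqslant2$, so that $I_\alpha A_\p=(2,x_\alpha)$ and $\Lambda=\Lambda'\oplus\Z\Psi^\vee$. After multiplying by a unit, write $f=\sum_jc_j\prod_\alpha x_\alpha^{j_\alpha}$ with $c_j\in R_\p[\Lambda']$. Then $\ord_\q f=\min_j(v_2(c_j)+j(U))$, where $v_2$ is the $2$-adic valuation. The inequalities for all $U$ give
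$$v_2(c_j)\geqslant\sum_\alpha\max(m_\alpha-j_\alpha,0).$$
So every term of $f$ lies in $I^m$.

We turn to (2). By (\ref{eq:coset}), $w\lambda-\lambda\in\Q U^\vee$ for all $\lambda$. So $w$ fixes the orthogonal complement of $U^\vee$ pointwise. This finishes the proof if $|U|\leqslant1$. Otherwise $\p=(2)$, and $w$ acts trivially on $\Lambda^*/2\Lambda^*$. For $\alpha\in U$, the integer $\langle w\alpha/2,\alpha^\vee\rangle$ is then odd. By Lemma \ref{Lem:Psi}, $w\alpha=\pm\alpha$. Hence $w\in W_\Psi$.
\end{proof}

\begin{Rem}\label{Rem:J}
The module $A/I_\alpha^n$ has a finite filtration whose quotients are free over $R/(y_\alpha)$. Hence $I_\alpha^n=\bigcap_\p I_\alpha^nA_\p$. If $|\Psi|\leqslant1$ for every $\p$, we get $J_d=\bigcap_\alpha I_\alpha^{d_\alpha}$. The same argument always applies over $R[1/2]$.
\end{Rem}

\subsection{Operators attached to a root}
For $\alpha\in\Psi$, define the following inside $F[\Lambda]\#W$:
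$$u_\alpha:=x_\alpha/y_\alpha,\qquad\partial_\alpha:=y_\alpha^{-1}(1-s_\alpha),\qquad\Bcal_\alpha:=A_\p+A_\p u_\alpha+A_\p\partial_\alpha.$$
We use the convention $\Bcal_\alpha^0=A_\p$. The element $\epsilon:=y_\alpha^{-1}+y_{-\alpha}^{-1}$ equals $0$ in case (H) and $1$ in case (K). We drop the index $\alpha$ in the next lemma.

\begin{Lem}\label{Lem:rank1}
\begin{enumerate}
\item The operator $\partial$ maps $A_\p u^j$ into $A_\p u^j+A_\p u^{j+1}$.
\item $\Bcal$ is an $A_\p$-bimodule, and $\Bcal s=\Bcal$.
\item For $n\geqslant0$, we have $\Bcal^n=\sum_{0\leqslant j\leqslant n}A_\p u^j+\sum_{0\leqslant j<n}A_\p u^j\partial$.
\end{enumerate}
\end{Lem}
\begin{proof}
The reflection $s$ is trivial on $R/(y)$, so it acts on $A_\p$. It is trivial on $A_\p/(x,y)$. We have $s(u)=cu$, where $c=z^{-\alpha^\vee}$ in case (H) and $c=z^{-\alpha^\vee}e^{-\alpha}$ in case (K). As $c\equiv1$ modulo $(x,y)$, we get $(1-s)(au^j)\in(x,y)u^j$ for $a\in A_\p$. This proves (1).

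Claim (2), and then (3) by induction on $n$, follow from (1) and the relations
$$s=1-y\partial,\qquad\partial s=-\partial,\qquad\partial f=\partial(f)+s(f)\partial,\qquad\partial^2=\epsilon\partial,$$
where $f\in\K$.
\end{proof}

Write $\bd:=(d_\alpha)_{\alpha\in\Psi}$, and set
$$L_d^\p:=\Delta^{-d}I^{\bd},\qquad M_d^\p:=\sum_{w\in W}\Big(\prod_{\alpha\in\Psi}\Bcal_\alpha^{d_\alpha}\Big)w,$$
where an empty product means $A_\p$. By definition, $L_d=\bigcap_\p L_d^\p$. The module $L_d^\p$ is spanned over $A_\p$ by the products $\prod_\alpha u_\alpha^{j_\alpha}$ with $0\leqslant j_\alpha\leqslant d_\alpha$.

By orthogonality, $u_\alpha,\partial_\alpha,s_\alpha$ commute with $u_\beta,\partial_\beta,s_\beta$ for $\alpha\neq\beta$. So $M_d^\p$ is the left $A_\p$-span of the elements
\begin{equation}\label{eq:span}
\Big(\prod_{\alpha\in\Psi}u_\alpha^{j_\alpha}\partial_\alpha^{i_\alpha}\Big)w,\qquad i_\alpha\in\{0,1\},\quad 0\leqslant j_\alpha\leqslant d_\alpha-i_\alpha,\quad w\in W.
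\end{equation}
For $S\subset\Psi$, let $1_S$ be its indicator function and $\delta_S:=\prod_{\alpha\in S}(1-s_\alpha)$. Then
\begin{equation}\label{eq:normal_form}
\Delta^dM_d^\p=\bigoplus_{v}\bigoplus_{S\subset\Psi}I^{\bd-1_S}\,\delta_S\,v,
\end{equation}
where $v$ runs over representatives of $W_\Psi\backslash W$. To see this, note that $\delta_Ss_\alpha$ equals $-\delta_S$ for $\alpha\in S$, and $\delta_S-\delta_{S\cup\{\alpha\}}$ for $\alpha\in\Psi\setminus S$. So the right side is stable under right multiplication by $W$, and (\ref{eq:normal_form}) follows from (\ref{eq:span}).

\subsection{Description of the bimodule}
Put $M_d:=\bigcap_\p M_d^\p$. Note that $L_d$ is $W$-stable, because $I_{-\alpha}=I_\alpha$ and $y_{-\alpha}/y_\alpha$ is a unit.

\begin{Prop}\label{Prop:Hom}
\begin{enumerate}
\item For $d,k\geqslant0$, we have $L_kM_d\subset M_{d+k}$, and every operator in $M_d$ maps $L_k$ into $L_{d+k}$.
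\item We have $M_d=\Hom_{A^W}(A,L_d)$ inside $\K\#W$.
\end{enumerate}
\end{Prop}
\begin{proof}
The first claim of (1) follows from (\ref{eq:span}). For the second, note that $w(L_k)\subset L_k^\p$. By Lemma \ref{Lem:rank1}(1), the operators (\ref{eq:span}) therefore map $L_k$ into $L_{d+k}^\p$. Taking $k=0$ gives one inclusion in (2).

For the other inclusion, let $\phi\in\Hom_{A^W}(A,J_d)$. We must show that $\phi\in\Delta^dM_d^\p$ for each $\p$. We do this in three steps.

{\it Step 1}. Choose $f\in R$ with trivial stabilizer in $W$. Evaluating $\phi$ on the powers of $f$ and inverting a Vandermonde matrix over $F$, we see that $\phi\in F[\Lambda]\#W$. Write $\phi=\sum_{S,v}\phi_{S,v}\delta_Sv$. By (\ref{eq:normal_form}) and Lemma \ref{Lem:valuations}(1), it suffices to prove that
\begin{equation}\label{eq:goal}
\ord_\q\phi_{S,v}\geqslant\bd(U)-|S\cap U|
\end{equation}
for each prime $\q$ of type $U$. Replacing $\phi$ by $\phi v^{-1}$, we may take $v=1$.

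{\it Step 2}. Let $\mathcal H$ be the set of all $\phi'\in\K\#W$ such that $\ord_\q\phi'(a)\geqslant\bd(U)$ for all $a\in A$. It is an $A_\q$-$A$-bimodule containing $\phi$. The ring $A_\q\otimes_\Z A$ acts on $\K w$ through the surjection onto $A_\q$ given by $a\otimes b\mapsto a\,w(b)$.

Let $w'\in W_\Psi$ and $w\notin W_\Psi$. By Lemma \ref{Lem:valuations}(2), there is $b\in A$ with $w'(b)-w(b)\notin\q$. So the kernels of the two corresponding surjections are comaximal. By the Chinese remainder theorem, some element of $A_\q\otimes A$ acts as the projection onto $\K\#W_\Psi$. Hence $\phi':=\sum_S\phi_{S,1}\delta_S$ lies in $\mathcal H$.

{\it Step 3}. For $\alpha\in\Psi$, we choose $a_\alpha\in A$ that is fixed by $s_\beta$ for all $\beta\in\Psi\setminus\{\alpha\}$ and satisfies
$$\ord_\q(a_\alpha-s_\alpha a_\alpha)=1_U(\alpha).$$
For $\alpha\notin U$, take $a_\alpha=z^{\alpha^\vee}$ and use (\ref{eq:coset}). For $\alpha\in U$ with $\alpha^\vee$ primitive, choose $\chi\in\Lambda^*$ with $\langle\chi,\alpha^\vee\rangle=1$, taking $\chi=\alpha/2$ if $|\Psi|\geqslant2$. Then let $a_\alpha$ be $\chi$ in case (H) and $e^\chi$ in case (K). In the remaining case, $\alpha^\vee=2\lambda$ and $\Psi=\{\alpha\}$, and we take $a_\alpha=z^\lambda$.

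We now have
$$\phi'\Big(\prod_{\alpha\in S}a_\alpha\Big)=\sum_{S'\subset S}\phi_{S',1}\prod_{\alpha\in S'}(a_\alpha-s_\alpha a_\alpha)\prod_{\alpha\in S\setminus S'}a_\alpha.$$
The left side has order at least $\bd(U)$. By induction on $|S|$, so do the terms with $S'\neq S$. The same bound follows for the term $S'=S$, and this is (\ref{eq:goal}).
\end{proof}

\section{Borel--Moore homology and K-theory}\label{S_homology}
In this section we identify the image of $\iota$ with $M_d$.

\subsection{General properties}\label{SS_general}
We use the following standard facts about $T$-varieties, see \cite{EG1,EG2,Th}. In case (K), the fundamental class means the class of the structure sheaf. For ind-varieties, $h^T$ is the colimit over closed $T$-stable subvarieties.
\begin{itemize}
\item[(a)] There are proper pushforwards. For $Z'\subset Z$ closed, the sequence $h^T(Z')\to h^T(Z)\to h^T(Z\setminus Z')\to0$ is exact. If $Z$ is a representation, its fundamental class generates $h^T(Z)$ over $R$.
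\item[(b)] If $Z^T$ is finite, the classes of the fixed points form a basis of $h^T(Z)\otimes_RF$.
\item[(c)] In this situation, suppose a closed $T$-stable subvariety is smooth at a fixed point $q$, with nonzero tangent weights $\chi_i$. Then the coefficient of $q$ in its fundamental class is $\prod_iy_{\chi_i}^{-1}$.
\end{itemize}

\subsection{Equivalued unramified affine Springer fibers}
We first construct regular data. The use of exotic representations to obtain unequal parameters comes from work of Kato \cite{Ka} and Antor \cite{An} on affine Hecke algebras.

\begin{Lem}\label{Lem:data}
A regular datum of type $\theta$ exists if $\theta$ is constant. It exists for every $\theta$ if $\Phi$ is irreducible with two root lengths and $\operatorname{char}\Bbbk$ is the ratio $p\in\{2,3\}$ of the squared lengths.
\end{Lem}
\begin{proof}
Let $\mathfrak s$ be the Lie algebra of the simply connected cover of $(G,G)$. Let $E_\alpha$ be its Chevalley root vectors and $h_\alpha:=[E_\alpha,E_{-\alpha}]$. The $h_\alpha$ with $\alpha$ simple form a basis of $\mathfrak s^T$. By $W$-invariance, all $h_\alpha$ are nonzero. For constant $\theta$, take $N=\mathfrak s^*$ and any $\gamma\in N^T$ with $\gamma(h_\alpha)\neq0$ for all $\alpha$. Then $(E_\alpha\gamma)(E_{-\alpha})=-\gamma(h_\alpha)\neq0$.

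In the second case, the $E_\alpha$ and $h_\alpha$ with $\alpha$ short span a $G$-submodule $\mathfrak n\subset\mathfrak s$ \cite[Section 7.1]{CGP}. In the coroot of a short root, the coroot of each long simple root has coefficient divisible by $p$. Hence $h_\beta\notin\mathfrak n$ for long simple $\beta$, and so for all long $\beta$. Take $N=\mathfrak n^*\oplus(\mathfrak s/\mathfrak n)^*$, with the two summands placed in the degrees prescribed by $\theta$. By the same computation, a general $\gamma\in N^T$ works.
\end{proof}

We also need the fiber $\Gr_{e_d}:=\{gG[[t]]\mid g^{-1}e_d\in N[[t]]\}$ in the affine Grassmannian $\Gr$.

View an affine root $a=\alpha+n$ as a function on $\Lambda_\R$. Let $U_a$ be the root subgroup with Lie algebra $t^n\g_\alpha$. For $q\in\Lambda_\R$, let $\bN(q)$ be the closed span of the weight spaces $t^nN_\chi$ with $\chi(q)+n\geqslant0$. It is stable under $U_a$ whenever $a(q)\geqslant0$. If $z^\lambda$ acts on $\Lambda_\R$ as the translation by $\lambda$, then $w\bN(q)=\bN(wq)$ for $w\in\widetilde W$.

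Fix rational points $\xi,\eta$ of the open fundamental alcove, where $\xi$ has trivial stabilizer in $\widetilde W$. Then $\bN=\bN(\xi)$. We label the $T$-fixed points of $\Fl$ by $q\in\widetilde W\xi$, and those of $\Gr$ by $q\in\Lambda$. In both cases, the Bruhat order is generated by
\begin{equation}\label{eq:Bruhat}
s_aq\prec q\quad\text{whenever}\quad a(\eta)>0>a(q).
\end{equation}
Let $n_\alpha(q)$ be the number of integers strictly between $\alpha(\eta)$ and $\alpha(q)$. Neither this number nor the order depends on $\eta$.

For the standard datum, the next lemma is contained in \cite{GKM1}.

\begin{Lem}\label{Lem:paving}
\begin{enumerate}
\item The intersection of $\Fl_{e_d}$, or of $\Gr_{e_d}$, with the orbit $\mathbf Iq$ is isomorphic to a representation of $T$. Its weights are roots, and $\pm\alpha$ occur $\min(d_\alpha,n_\alpha(q))$ times in total.
\item For $\nu\in\Lambda$, the variety $\Gr_{e_d}\cap G[[t]]\nu$ is smooth at $\nu$. Its tangent weights are roots, and $\pm\alpha$ occur $\min(d_\alpha,|\alpha(\nu)|)$ times in total.
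\end{enumerate}
\end{Lem}
\begin{proof}
Put $o=\eta$ in (1). Put $o=0$ and $q=\nu$ in (2). Let $\mathbb U$ be the product of the $U_a$ with $a(o)\geqslant0>a(q)$. The map $g\mapsto gq$ identifies $\mathbb U$ with the orbit in (1), and with an open subset of the orbit in (2).

Let $\tau$ act on $N^i((t))$ as multiplication by $t^{di}$. Inside $\mathbb U$, the Springer fiber is the zero locus of
$$\varphi:\mathbb U\to\tau\bN(o)/(\tau\bN(o)\cap\bN(q)),\qquad g\mapsto g^{-1}e_d.$$
The target is the sum of the lines $t^{n+d_\alpha}N_\alpha$, indexed by those $a=\alpha+n$ with $a(o)\geqslant0$ and $a(q)<-d_\alpha$. Since $\g_\alpha\gamma\neq0$, the differential of $\varphi$ at $1$ maps $\operatorname{Lie}U_a$ onto the line indexed by $a$. So the zero locus is smooth at $1$. Its tangent weights are the linear parts of the affine roots $a$ with $a(o)\geqslant0$ and $-d_\alpha\leqslant a(q)<0$. Counting these gives the stated multiplicities.

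In case (1), give $U_a$ degree $a(\eta)$, and give $t^{n+di}N^i_\chi$ degree $\chi(\eta)+n$. Then $\varphi$ is homogeneous and $\Bbbk[\mathbb U]$ is positively graded. The components of $\varphi$, together with the coordinates on the remaining $U_a$, are homogeneous and give a basis of the cotangent space at $1$. By the graded Nakayama lemma, they form a coordinate system on $\mathbb U$. They are also $T$-eigenvectors, so the zero locus is a representation.
\end{proof}

Write $f\sim f'$ if $f/f'\in R^\times$. Let $b_{q,d}$ be the fundamental class of the closure of the cell in Lemma \ref{Lem:paving}(1).

\begin{Cor}\label{Cor:basis}
The classes $b_{q,d}$ form an $R$-basis of $h^T(\Fl_{e_d})$, respectively of $h^T(\Gr_{e_d})$, and localization is injective. The localization of $b_{q,d}$ is supported on the points $q'\preceq q$. Its coefficient at $q$ is
\begin{equation}\label{eq:leading}
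c_{q,d}\sim\prod_{\alpha\in\Phi^+}y_\alpha^{-\min(d_\alpha,n_\alpha(q))}.
\end{equation}
The pushforward $h^T(\Fl_{e_d})\to h^T(\Gr_{e_d})$ is surjective.
\end{Cor}
\begin{proof}
The classes generate by (a) of Section \ref{SS_general}. By (b) and (c), they are triangular with leading coefficients (\ref{eq:leading}), and hence independent.

Let $w$ be the shortest element of $z^\lambda W$. Its Schubert cell maps isomorphically onto $\mathbf I\lambda$, so $n_\alpha(w\xi)=n_\alpha(\lambda)$ for all $\alpha$. Thus the images of the classes $b_{w\xi,d}$ form a triangular family with the leading coefficients of a basis. They are therefore a basis.
\end{proof}

From now on, we regard $h^T(\Fl_{e_d})$ as a subset of $F[\Lambda]\#W$ and $h^T(\Gr_{e_d})$ as a subset of $F[\Lambda]$. The pushforward becomes $\phi\mapsto\phi(1)$. Both are left $A$-modules, since $t^\lambda$ fixes $e_d$.

\subsection{The image of the localization map}
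\begin{Prop}\label{Prop:image}
We have $h^T(\Fl_{e_d})=M_d$ and $h^T(\Gr_{e_d})=L_d$.
\end{Prop}
\begin{proof}
Both left sides are free over $R$. So each is the intersection of its localizations at the height one primes. By (\ref{eq:span}), evaluation at $1$ maps $M_d^\p$ onto $L_d^\p$. In view of Corollary \ref{Cor:basis}, it is enough to prove that $h^T(\Fl_{e_d})_\p=M_d^\p$.

In this proof, $\alpha$ ranges over the roots in $\Psi$ with $d_\alpha>0$. Put $s'_\alpha:=z^{\alpha^\vee}s_\alpha$. The elements $s_\alpha,s'_\alpha$ generate a product $W'$ of infinite dihedral groups. The set
$$\mathcal V:=\{v\in\widetilde W\mid0<\alpha(v\xi)<1\text{ for all }\alpha\}$$
is a set of representatives for $W'\backslash\widetilde W$.

{\it Step 1}. Put $\partial'_\alpha:=y_\alpha^{-1}(1-s'_\alpha)=u_\alpha+z^{\alpha^\vee}\partial_\alpha$, and
$$D_\alpha:=\frac1{y_{-\alpha}}+\frac1{y_\alpha}s_\alpha=\epsilon-\partial_\alpha,\qquad
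D'_\alpha:=\frac1{y_\alpha}+\frac1{y_{-\alpha}}s'_\alpha=\epsilon-\frac{y_\alpha}{y_{-\alpha}}\partial'_\alpha.$$
The elements $1,D_\alpha,D'_\alpha$ span $\Bcal_\alpha$ as a left $A_\p$-module. By Lemma \ref{Lem:rank1}(2), the product $\prod_\alpha\Bcal_\alpha^{d_\alpha}$ is stable under right multiplication by $\Lambda$ and by $W'$. Hence $M_d^\p$ is the left $A_\p$-span of the elements
\begin{equation}\label{eq:words}
\Big(\prod_\alpha\omega_\alpha\Big)v,
\end{equation}
where $v\in\mathcal V$ and $\omega_\alpha$ is a word of length at most $d_\alpha$ in $D_\alpha,D'_\alpha$.

{\it Step 2}. We show that the element (\ref{eq:words}) lies in $h^T(\Fl_{e_d})$. By Lemma \ref{Lem:Psi}, the root homomorphisms combine into a homomorphism $\prod_\alpha\operatorname{SL}_2\to G$. The product of the standard Iwahori subgroups fixes the point $v\in\Fl$. We get a $T$-equivariant map $\prod_\alpha\Fl_{\operatorname{SL}_2}\to\Fl$ given by $g\mapsto gv$.

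Consider the product of the Bott--Samelson varieties attached to the words $\omega_\alpha$. By the fixed point formula (c), the pushforward of its fundamental class to $\Fl$ is (\ref{eq:words}), as in \cite{KK}. It remains to check that its image lies in $\Fl_{e_d}$.

A point of the image has the form $gq$. Here $q=(\prod_\alpha w_\alpha)v\xi$, where $w_\alpha$ has length at most $d_\alpha$ in its dihedral group, and $g=\prod_\alpha g_\alpha$ parametrizes the corresponding product of Schubert cells. Each $g_\alpha$ lies in a product of groups $U_a$. These $a$ have a common linear part $\pm\alpha$ and satisfy $a(q)>-d_\alpha$. By Lemma \ref{Lem:Psi}, no sum of two or more of these linear parts is a weight of $N$. So $g^{-1}e_d-e_d$ lies in the sum of the corresponding lines $t^{n+d_\alpha}N_{\pm\alpha}$, where $a=\pm\alpha+n$. These lines lie in $\bN(q)$, and so does $e_d$. Thus $gq\in\Fl_{e_d}$. We conclude that $M_d^\p\subset h^T(\Fl_{e_d})_\p$.

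{\it Step 3}. For the opposite inclusion, we find a triangular family in $M_d^\p$ whose leading coefficients agree with (\ref{eq:leading}) up to units of $R_\p$.

Fix $\alpha$. Label $z^{k\alpha^\vee}$ by $2k$ and $z^{k\alpha^\vee}s_\alpha$ by $2k-1$. The element with label $n$ has dihedral length $|n|$. For $1\leqslant j\leqslant d_\alpha$, the two elements
$$z^{k\alpha^\vee}u_\alpha^{j-1}\partial_\alpha,\qquad z^{k\alpha^\vee}u_\alpha^{j-1}\partial'_\alpha$$
lie in $\Bcal_\alpha^{d_\alpha}$. They are supported on intervals of $2j$ consecutive labels, beginning at $2k-1$ and at $2k$ respectively. The coefficients at both ends of the intervals are $\pm y_\alpha^{-j}$.

Given $n\neq0$, take $j=\min(d_\alpha,|n|)$, and take the interval that has $n$ as an endpoint and extends towards $0$. All its other labels have absolute value less than $|n|$. For $n=0$, take the element $1$.

Now write any $w\in\widetilde W$ as $(\prod_\alpha w_\alpha)v$ with $v\in\mathcal V$. Then $n_\alpha(w\xi)$ is the dihedral length of $w_\alpha$. Multiply the elements just attached to the $w_\alpha$, and multiply by $v$ on the right. The result lies in $M_d^\p$. By (\ref{eq:Bruhat}), it is supported on points $\preceq w\xi$. Its coefficient at $w\xi$ is $c_{w\xi,d}$ times a unit of $R_\p$. So these elements form a basis of $h^T(\Fl_{e_d})_\p$.
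\end{proof}

\section{Degeneration of the bimodules}\label{S_degeneration}
Put $\bM:=\bigoplus_{d\geqslant0}M_d$. By Proposition \ref{Prop:Hom}, it is a graded $\bL$-module. Throughout this section, $\bV$ denotes either $\bL$ or $\bM$, with its basis $b_{q,d}$. We prove the following statement.

\begin{Prop}\label{Prop:CM}
The ring $\bL$ is finitely generated over $\Z$, and $\bV$ is a finitely generated maximal Cohen--Macaulay $\bL$-module. Let $\bL_+$ be the ideal of elements of positive degree. Then $H^i_{\bL_+}(\bV)_d=0$ for all $i\geqslant0$ and all $d\geqslant0$.
\end{Prop}

\subsection{A fan and a convex function}
Let $r=\dim T$, and write points of $\Lambda_\R\oplus\R$ as $(p,d)$. Consider the hyperplanes
$$d=0,\qquad\alpha(p)=0,\qquad\alpha(p)=d\theta_\alpha,\qquad\chi(p)=0,$$
where $\alpha\in\Phi$ and $\chi$ runs over a basis of $(\Lambda^*)^W$. They cut out a complete projective fan that is stable under $W\times\{\pm1\}$. Let $\Sigma$ be its barycentric subdivision, where the barycenter of a cone is the sum of its primitive ray generators.

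The fan $\Sigma$ is simplicial and stable under the same group. It is projective, being an iterated star subdivision \cite[Section 11.1]{CLS}. Averaging a strictly convex support function gives a rational, piecewise linear, $W\times\{\pm1\}$-invariant function $\psi$ such that
\begin{equation}\label{eq:convex}
\psi(m+m')\leqslant\psi(m)+\psi(m'),
\end{equation}
with equality if and only if $m,m'$ lie in a common cone. In particular, $\psi>0$ away from the origin. Distinct $W$-conjugate points never lie in a common cone. Therefore
\begin{equation}\label{eq:hull}
\psi(p',d)<\psi(p,d)\quad\text{for }p'\in\operatorname{conv}(Wp)\setminus Wp.
\end{equation}

To the basis element $b_{q,d}$ we attach the point $m(q,d):=(q-\eta,d)$. These points form the part with $d\geqslant0$ of a finite union of cosets of $\Lambda\oplus\Z$. We now choose $\eta$ so that these cosets miss every hyperplane spanned by a wall of $\Sigma$, except for $d=0$. This excludes only a locally finite union of hyperplanes of values of $\eta$.

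Call a maximal cone of $\Sigma$ in the half-space $d\geqslant0$ a \emph{chamber}. By our choice of $\eta$, each $m(q,d)$ lies in exactly one chamber. Rescale $\psi$ so that it takes integer values on these points and on $\Lambda\oplus\Z$.

We claim that
\begin{equation}\label{eq:monotone}
q'\prec q\quad\Longrightarrow\quad\psi(m(q',d))<\psi(m(q,d)).
\end{equation}
It suffices to take $q'=s_aq$ as in (\ref{eq:Bruhat}), with $a=\alpha+n$. Put $p=q-\eta$. Then $q'-\eta=p-a(q)\alpha^\vee$, and $\alpha(p)=a(q)-a(\eta)<a(q)<0$. So $q'-\eta$ lies strictly between $p$ and $s_\alpha p$, and (\ref{eq:hull}) applies.

Filter $\bV$ by placing $b_{q,d}$ in level $\psi(m(q,d))$. By (\ref{eq:monotone}) and triangularity, the level of a nonzero element of degree $d$ is the maximum of $\psi(m(q,d))$ over the points $q$ of its support.

\subsection{The associated graded module}
Let $\mathcal R$ be the set of primitive generators $\rho=(\mu,k)$ of rays of $\Sigma$ with $\mu$ dominant and $k\geqslant0$. For such $\rho$, let $g_\rho\in L_k$ be the fundamental class of the closure of $\Gr_{e_k}\cap G[[t]]\mu$. It is supported in $\operatorname{conv}(W\mu)$. By Lemma \ref{Lem:paving}(2), its coefficient at $\nu\in W\mu$ is
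\begin{equation}\label{eq:vertex}
c'_{\nu,k}\sim\prod_{\alpha\in\Phi^+}y_\alpha^{-\min(k\theta_\alpha,|\alpha(\nu)|)}.
\end{equation}

Let $\sS:=R[Z_\rho\mid\rho\in\mathcal R]$, where $Z_\rho$ has degree $k$ and level $\psi(\rho)$. It acts on $\bV$ via $Z_\rho\mapsto g_\rho$. The $r+1$ ray generators of a chamber $\sigma$ are $W$-conjugate to distinct elements of $\mathcal R$. Let $\sS_\sigma$ be the quotient of $\sS$ by all the other variables. Let $k_\sigma>0$ be the sum of the degrees of the $r+1$ variables that remain.

\begin{Lem}\label{Lem:gr}
The module $\bV$ is a filtered $\sS$-module. Its associated graded module is a finite direct sum of modules $\sS_\sigma(-j)$, where $\sigma$ is a chamber and the generator has degree $0\leqslant j<k_\sigma$.
\end{Lem}
\begin{proof}
Let $m=m(q,d)$ lie in the chamber $\sigma$, and let $\rho=(\mu,k)\in\mathcal R$. The product $g_\rho b_{q,d}$ is a sum of terms located at the points $m(q',d)+(\nu,k)$, with $q'\preceq q$ and $\nu\in\operatorname{conv}(W\mu)$. By (\ref{eq:convex})--(\ref{eq:monotone}), the value of $\psi$ at such a point is at most $\psi(m)+\psi(\rho)$. Equality holds exactly when $q'=q$, $\nu\in W\mu$ and $(\nu,k)\in\sigma$. There is at most one such $\nu$. So the action is filtered, and $Z_\rho$ kills the symbol of $b_{q,d}$ if no such $\nu$ exists.

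Suppose that $\nu$ exists, and put $p=q-\eta$. For each root $\alpha$, the number $\alpha(p)$ is nonzero, and $\alpha(\nu)$ is zero or has the same sign. Hence
$$n_\alpha(q+\nu)=n_\alpha(q)+|\alpha(\nu)|.$$
Moreover, $|\alpha(p)|\neq d_\alpha$ by the choice of $\eta$. Since $(p,d)$ and $(\nu,k)$ lie in one cone, there are two possibilities:
\begin{itemize}
\item $|\alpha(p)|<d_\alpha$, and then $n_\alpha(q)\leqslant d_\alpha$ and $|\alpha(\nu)|\leqslant k\theta_\alpha$;
\item $|\alpha(p)|>d_\alpha$, and then $n_\alpha(q)\geqslant d_\alpha$ and $|\alpha(\nu)|\geqslant k\theta_\alpha$.
\end{itemize}
In both cases the minima in (\ref{eq:leading}) and (\ref{eq:vertex}) add up, so $c'_{\nu,k}c_{q,d}\sim c_{q+\nu,d+k}$. Thus $Z_\rho$ sends the symbol of $b_{q,d}$ to a unit multiple of the symbol of $b_{q+\nu,d+k}$.

Let $\rho_0,\dots,\rho_r$ be the ray generators of $\sigma$. We have shown that the symbols located in $\sigma$ span a free $\sS_\sigma$-module. A basis is given by those located at the points $\sum_i\lambda_i\rho_i$ with $0\leqslant\lambda_i<1$. There are finitely many of these, and their degrees are less than $k_\sigma$.
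\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:CM}]
By Lemma \ref{Lem:gr}, both $\bL$ and $\bM$ are finitely generated over $\sS$. This gives the finiteness claims.

Put $c:=|\mathcal R|-r-1$. Each $\sS_\sigma$ has a Koszul resolution of length $c$ over $\sS$. A graded free resolution of $\gr\bV$ lifts to a free resolution of $\bV$. So $\bV$ has projective dimension at most $c$.

On the other hand, $\bV$ is torsion free over the domain $\bL$, whose fraction field has transcendence degree $r+1$ over $F$. So the annihilator of $\bV$ in the regular ring $\sS$ is a prime of height $c$. By the Auslander--Buchsbaum formula, $\bV$ is Cohen--Macaulay over $\sS$. It is therefore maximal Cohen--Macaulay over $\bL$.

The ideals $\sS_+\bL$ and $\bL_+$ have the same radical, so we may compute local cohomology over $\sS$. The modules $H^i_{\sS_+}(\sS_\sigma(-j))$ live in degrees at most $j-k_\sigma<0$. Hence $H^i_{\sS_+}(\gr\bV)_d=0$ for $d\geqslant0$.

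Let $\bV_{\mathsf h}$ be the Rees module of the filtration, where $\mathsf h$ has degree $0$ and level $1$. It is finitely generated over $\sS[\mathsf h]$. So each $H^i_{\sS_+}(\bV_{\mathsf h})_d$ is finitely generated over $\sS_0[\mathsf h]$, and its grading by level is bounded below. For $d\geqslant0$, the element $\mathsf h$ acts on it surjectively, because $\bV_{\mathsf h}/\mathsf h\bV_{\mathsf h}=\gr\bV$. So it vanishes. The long exact sequence for multiplication by $\mathsf h-1$ now gives $H^i_{\sS_+}(\bV)_d=0$.
\end{proof}

\section{Proofs of the main theorems}\label{S_proofs}
\subsection{Proofs of Theorems \ref{Thm:iso} and \ref{Thm:vanishing}}
By Proposition \ref{Prop:CM} and Noether's theorem, $\bL^W$ is finitely generated and $\bL$ is finite over it. So $X$ is projective over $Y$. Since $A\subset L_d\subset\K$, the function field of $X$ is $\K^W$.

Identify $\bL$ with $\bigoplus_dJ_d\zeta^d\subset F[\Lambda][\zeta]$. By Lemma \ref{Lem:valuations}(1), this subring is cut out by the nonnegativity of the valuations
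$$\sum_df_d\zeta^d\mapsto\min_d\big(\ord_\q f_d-d\,\theta(U)\big).$$
Hence $\bL$, $\bL^W$ and $X$ are normal.

The sheaf $\Pro(d)$ is associated with the shifted $\bL^W$-module $\bL(d)$. We claim that $\Ecal(d)$ is associated with $\bM(d)$. Let $f\in L_k^W$ be nonzero, with $k>0$, and let $X_f\subset X$ be the corresponding affine open set. The sections of $\Pro(d)$ on $X_f$ form the subset $\bigcup_nf^{-n}L_{d+nk}$ of $\K$. We must show that
$$\Gamma(X_f,\Ecal(d))=\bigcup_nf^{-n}M_{d+nk}\quad\text{inside }\K\#W.$$
The inclusion $\supset$ follows from Proposition \ref{Prop:Hom}(1). Conversely, let $\phi$ be a section of $\Ecal(d)$ on $X_f$. Since $A$ is finite over $A^W$, we have $f^n\phi(A)\subset L_{d+nk}$ for some $n$. By Proposition \ref{Prop:Hom}(2), $f^n\phi\in M_{d+nk}$. This proves the claim.

It now follows from Proposition \ref{Prop:CM} that $\Pro(d)$ and $\Ecal(d)$ are maximal Cohen--Macaulay. The vanishing of local cohomology gives
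\begin{equation}\label{eq:sections}
R\Gamma(X,\Pro(d))=L_d,\qquad R\Gamma(X,\Ecal(d))=M_d\qquad(d\geqslant0).
\end{equation}
Together with Propositions \ref{Prop:Hom}(2) and \ref{Prop:image}, this proves Theorem \ref{Thm:iso}.

Finally, a finite affine \v Cech complex of $\Ecal(d)$, augmented by $M_d$, is a bounded exact complex of torsion free abelian groups. It remains exact after tensoring with any ring $C$. This completes the proof of Theorem \ref{Thm:vanishing}.\qed

\subsection{Proof of Theorem \ref{Thm:negative}}
Here all rings, modules and schemes on the coherent side are tensored with $\C$. We show that both sides of the theorem equal $\bigoplus_i\Ext^i_A(M_d,A)$. On the topological side, this is similar to the Tor formula for the quotient by the lattice in \cite[Lemma 3.7]{HKL}.

{\it Step 1}. The variety $X$ is Cohen--Macaulay, since $\Ocal_X$ is a direct summand of $\Pro$. We show that $\omega_X\cong\Ocal_X$. This can be checked in codimension one.

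The ring $\bL$ is free over $R$, so $\widetilde X\to\h$ is flat. It therefore suffices to work over the set $\h^\circ$ where at most one positive root vanishes. Over this set, $\widetilde X$ is the blow-up of $\h^\circ\times T^\vee$ along the disjoint smooth codimension two subvarieties defined by the $I_\alpha$. The reflection $s_\alpha$ fixes the corresponding subvariety pointwise and acts by $-1$ on its normal bundle.

No element $w\neq1$ fixes a divisor in $\h\times T^\vee$ pointwise. So the ramification divisors of $\widetilde X\to X$ are the exceptional divisors, each with index two. The $W$-invariant volume form on $\h\times T^\vee$ acquires a simple zero along each of them. Hence it descends to a generator of $\omega_X$.

{\it Step 2}. The sheaves $\sHom(\Pro(d),\Pro)$ and $\sHom(\Ecal(d),\Ocal_X)$ are reflexive. They agree on $X^{reg}$, where $\Pro$ and $\Pro(d)$ are locally free, so they are isomorphic. Since $\Ecal(d)$ is maximal Cohen--Macaulay, both equal $R\sHom(\Ecal(d),\omega_X)$.

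Apply Grothendieck duality to $X\to Y$ and to $\Spec A\to Y$, and use (\ref{eq:sections}). We get
\begin{equation}\label{eq:Ext}
R\Gamma(X,\sHom(\Pro(d),\Pro))\cong R\Hom_{A^W}(M_d,\omega_Y)\cong R\Hom_A(M_d,A).
\end{equation}

{\it Step 3}. Put $Z:=\Fl_{e_d}$. By \cite{KL}, it is locally of finite type, its irreducible components are projective, and $\Lambda$ permutes them freely with finitely many orbits.

Apply the construction of proper hypercoverings from \cite[Section 6.2]{De}. At each stage, resolve one component in each $\Lambda$-orbit $T$-equivariantly, and translate. We get a $T\times\Lambda$-equivariant proper hypercovering $Z_\bullet\to Z$, with $Z_i=\Lambda\times C_i$ and $C_i$ smooth projective. By cohomological descent, the double complex of smooth forms on $Z_\bullet$ computes $H^*(Z)$. The forms with compact support compute $H_c^*(Z)$.

On a smooth projective variety, the $dd^c$-lemma \cite{DGMS} gives quasi-isomorphisms
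$$(\Omega^*,\mathrm d)\longleftarrow(\ker\mathrm d^c,\mathrm d)\longrightarrow(H^*_{\mathrm d^c},0),$$
which are functorial for holomorphic maps. Applying them to each $Z_i$, we get
\begin{equation}\label{eq:split1}
H^*(Z)\cong\bigoplus_iH^i\big(H^*(Z_\bullet)\big).
\end{equation}
The restriction to $Z_0$ has as its kernel the sum of the terms with $i>0$.

The same argument applies, with compact supports, to the approximations $Z_\bullet\times^T(\C^n\setminus0)^r$ of the Borel construction. The generators of $R$ act through the Fubini--Study forms on $(\mathbb P^{n-1})^r$. These forms are $\mathrm d$-closed and $\mathrm d^c$-closed, and are compatible as $n$ varies. So we get an isomorphism of $A$-modules
\begin{equation}\label{eq:split2}
H^*_{T,c}(Z)\cong\bigoplus_iH^i\big(H^*_{T,c}(Z_\bullet)\big),
\end{equation}
where $\Lambda$ acts by pullback.

{\it Step 4}. By Lemma \ref{Lem:paving}, the space $H_*(Z,\C)$ is spanned by algebraic cycles. Hence $H_*(Z_0)\to H_*(Z)$ is surjective. So the terms with $i>0$ in (\ref{eq:split1}) vanish. Dually, the complex $H_*(Z_\bullet)\to H_*(Z)\to0$ is exact.

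Put $P_i:=\C[\Lambda]\otimes H^{BM}_T(C_i)$. Smooth projective varieties are equivariantly formal, so $P_i$ is a free $A$-module of finite rank. The terms of the complex $P_\bullet\to M_d\to0$ are graded free $R$-modules, each bounded below in the cohomological grading. Modulo the augmentation ideal of $R$, this complex becomes the exact complex above. By the graded Nakayama lemma, $P_\bullet$ is a free resolution of $M_d$.

Finally, the pairing $(\omega,c)\mapsto\sum_\lambda\langle\omega,z^\lambda c\rangle z^{-\lambda}$ identifies the complex $H^*_{T,c}(Z_\bullet)$ with $\Hom_A(P_\bullet,A)$. So the right side of (\ref{eq:split2}) is $\bigoplus_i\Ext_A^i(M_d,A)$. Comparing with (\ref{eq:Ext}) finishes the proof.\qed

\section{Applications}\label{S_applications}
\subsection{Completion at the identity}\label{SS_completion}
We work in case (H), with complex coefficients. Put $V:=\h\oplus\h^*$ and $A_{rat}:=\C[V]$. Let $X_{rat}$ be the smooth locus of a $\Q$-factorial terminalization of $V/W$, or of the partial resolution constructed in \cite[Section 2.1]{BL}. Let $\Pro_{rat}$ be the Procesi bundle chosen in \cite[Section 2.3]{BL}. We use three facts from \cite[Section 2]{BL}.
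\begin{itemize}
\item[(i)] Each exceptional divisor dominates the closure of a codimension two symplectic leaf of $V/W$.
\item[(ii)] Over the formal neighborhood of a point of such a leaf, $\Pro_{rat}$ is a sum of copies of $\Ocal\oplus\Ocal(1)$, pulled back from $T^*\mathbb P^1$. See the proof of \cite[Lemma 2.5]{BL}.
\item[(iii)] We have $\Gamma(\Pro_{rat})=A_{rat}$ as a module over $A_{rat}\#W$.
\end{itemize}

For a $W$-orbit $O\subset\Phi$, consider the character of $W$ that equals $-1$ on $s_\alpha$ exactly when $\alpha\in O$. Let $\mathcal L_O$ be the corresponding isotypic component of $\Pro_{rat}$. Put
$$\Ocal(\theta):=\bigotimes_O\mathcal L_O^{\theta_O},\qquad B_{d\theta}:=\Hom(\Pro_{rat},\Pro_{rat}\otimes\Ocal(\theta)^{\otimes d}).$$

\begin{Cor}\label{Cor:completion}
For every regular datum of type $\theta$, the completion of $h^T(\Fl_{e_d})\otimes\C$ at $1\in T^\vee$ is isomorphic, as a bimodule, to the completion of $B_{d\theta}$ at $0\in\h^*$.
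\end{Cor}

As in \cite{BL}, completion means tensoring with the complete local ring.

\begin{proof}
Let $V^\circ\subset V$ be the set of points whose stabilizer has order at most two. Let $\widetilde X^\circ$ be its blow-up along the fixed loci of the reflections, with exceptional divisors $\mathsf E_\alpha$, $\alpha\in\Phi^+$. Let $\pi:\widetilde X^\circ\to X^\circ$ be the quotient by $W$. By (i), $X^\circ$ is an open subset of $X_{rat}$ whose complement has codimension at least two. So we may compute on $X^\circ$.

By (ii), $\Pro_{rat}$ is globally generated on $X^\circ$. By (iii), it is then the quotient of $\Ocal\otimes_{A_{rat}^W}A_{rat}$ by its torsion. The same is true of $\pi_*\Ocal$, so these two bundles are equal. The image of $\pi^*\mathcal L_O$ in $\Ocal_{\widetilde X^\circ}$ is $\Ocal(-\sum_{\alpha\in O\cap\Phi^+}\mathsf E_\alpha)$. The projection formula gives
$$\Gamma(\Pro_{rat}\otimes\Ocal(\theta)^{\otimes d})\cong L_d^{rat}:=\Delta^{-d}\bigcap_{\alpha\in\Phi^+}(\alpha^\vee,\alpha)^{d_\alpha}.$$
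The factor $\Delta^{-d}$ makes this isomorphism equivariant for the $W$-action coming from $\Pro_{rat}$ alone. By adjunction,
$$B_{d\theta}=\Hom_{A_{rat}^W}(A_{rat},L_d^{rat}).$$

Identify the two complete local rings by $z^\lambda=\exp(\lambda)$. Then $x_\alpha$ becomes a unit multiple of $\alpha^\vee$. The points $1$ and $0$ are $W$-fixed, so the two completions are flat base changes over $\C[T^\vee]^W$ and $\C[\h^*]^W$. Such a base change commutes with finite intersections and with $\Hom$ from a finitely generated module. The claim follows from Theorem \ref{Thm:iso} and Remark \ref{Rem:J}.
\end{proof}

For $\theta=1$, the proof shows that $\Ocal(\theta)$ is the sign component of $\Pro_{rat}$, so $B_{d\theta}=B_d$. Our conventions on left and right are opposite to those of \cite{BL}. They are related by the anti-automorphism of $H$ that fixes $A$ and inverts the elements of $W$. After this change, the formulas of \cite[Sections 5.1, 5.2]{BL} at $\hbar=0$ say that their equivariant-centralizer-monodromy action is left multiplication in $F[\Lambda]\#W$, and their Chern--Springer action is right multiplication. So, for the standard datum, Corollary \ref{Cor:completion} is \cite[Theorem 1.1]{BL}.

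The bundles $\mathcal L_O$ generate $\operatorname{Pic}(X^\circ)$. Indeed, their restrictions generate $\operatorname{Pic}((V/W)^{reg})=\Hom(W,\C^\times)$, and their squares are the ideals of the exceptional divisors. The degree of $\Ocal(\theta)$ on a general fiber of the divisor indexed by $O$ is $\theta_O$. By Lemma \ref{Lem:data}, for simple $G$ the corollary therefore covers every line bundle for which these degrees are nonnegative.

\subsection{Langlands duality}
\begin{proof}[Proof of Corollary \ref{Cor:duality}]
By Theorem \ref{Thm:iso} and Remark \ref{Rem:J}, left multiplication by $\Delta^d$ gives an isomorphism of $A$-$H$-bimodules
$$K^T(\Fl_{e_d})\xrightarrow{\ \sim\ }\Hom_{A^W}\Big(A,\ \bigcap_{\alpha\in\Phi^+}(1-e^\alpha,\,1-z^{\alpha^\vee})^d\Big).$$
The right side does not change when $(\Lambda^*,\Phi)$ and $(\Lambda,\Phi^\vee)$ are interchanged. The subring $\Z[\Lambda^*]\subset A$ acts by equivariant parameters for $G$ and by translations for $G^\vee$. For $\Z[\Lambda]$ the roles are reversed.
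\end{proof}

\end{document}
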